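# On embedded minimal tori in riemannian three-spheres.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that every smooth riemannian metric on $\mathbb S^3$ admits at least five embedded minimal tori, as conjectured by White in 1989. The main step is a construction of infinitely many such tori near a degenerate stable minimal sphere which locally maximises area in its natural foliation.

## 1 - Introduction.

**1.1 - White's conjecture.** Minimal surfaces are the critical points of area. We begin by fixing the terms used to describe them. Let $g$ be a smooth riemannian metric over $\mathbb S^3$. By a *minimal surface* we mean a closed, connected, embedded surface of vanishing mean curvature. Its *index* is the number of negative eigenvalues of its Jacobi operator. It is *stable* whenever its index is zero, and *degenerate* whenever this operator has non-trivial kernel.

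By Brendle's theorem [1], the minimal tori of the round sphere are the Clifford tori. They form a copy of $\mathbb{RP}^2\times\mathbb{RP}^2$, over which every smooth function has at least five critical points. White showed in [22] that five minimal tori survive every small perturbation of the metric. Magaño & Smith showed in [8] that, for generic conformal perturbations, gradient lines also survive, as eternal mean curvature flows, and so obtained part of a Morse complex of the area functional over the space of embedded tori. Behind both results lies the question of how much of this Morse theory remains far from the round metric. In [21], White proposes

**Conjecture 1.1.1, White (1989)**

*Every riemannian metric over $\mathbb S^3$ admits at least five embedded minimal tori.*

He proves there that one exists when the Ricci curvature is positive. Under the same hypothesis, independently of related work of Li & Wang [7], Chu & Li show in [2]

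**Theorem 1.1.2, Chu & Li (2024)**

*Every metric of positive Ricci curvature over $\mathbb S^3$ admits at least five embedded minimal tori.*

Positive Ricci curvature excludes stable minimal spheres. When these are present, a min-max sequence of tori may converge to a multiple of such a sphere and yield no torus at all. We prove

**Theorem 1.1.3**

*Every smooth riemannian metric over $\mathbb S^3$ admits at least five embedded minimal tori.*

**Remark:** Theorem 1.1.3 follows from Theorems 1.2.1, 1.2.2 and 2.2.1, below.

**1.2 - Cores and crests.** A *slab* is a region $\mathbb S^2\times J$, with $J$ an interval, over which
$$g=\phi^2dt^2+g_t\qquad\text{and}\qquad \partial_t\,d\mu_t=A'(t)\,w\,d\mu_t. \tag{1.1}$$
Here $d\mu_t$ and $A(t)$ are the area form and area of the *leaf* $\mathbb S^2\times\{t\}$, and $w$ is smooth and positive with unit integral over each leaf. The mean curvature of a leaf thus has the sign of $A'(t)$.

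A *core* is a compact, connected domain $\Omega\subseteq\mathbb S^3$ with two properties. First, its interior contains no stable minimal sphere. Second, each boundary component is a stable minimal sphere, and is the end of a slab in $\Omega$ whose other leaves have non-zero mean curvature vector pointing towards it. When there are no stable minimal spheres, $\mathbb S^3$ is itself a core.

**Theorem 1.2.1**

*The interior of every core contains at least five minimal tori.*

A *crest* is a compact slab over which $A$ attains its maximum at an interior point where $A''=0$, and is strictly smaller at both ends.

**Theorem 1.2.2**

*Every crest, in any riemannian $3$-manifold, contains a sequence of minimal tori whose areas tend to infinity.*

**Remark:** Theorem 1.2.1 is proven in Chapter 3. Theorem 1.2.2 follows from Theorems 4.2.1 and 5.1.1. In Chapter 2 we show that every metric has a core or a crest.

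**1.3 - Stacks.** The proof of Theorem 1.2.1 follows the repeated min-max scheme of [2], which rests on the multiplicity one theorem of Wang & Zhou [18]. We remove stable spheres by attaching long ends, an idea due to Song [15]. We keep the tori out of these ends by an index argument in the manner of Marques & Neves [9].

Crests require a different approach, since min-max can genuinely produce higher multiplicity there (see [17]). In [19], Wang & Zhou obtain a second minimal *sphere* for arbitrary metrics by using the fact that a sufficiently large stack of leaves can lower its area. We use the same phenomenon, but build our surfaces by gluing. They consist of $k$ leaves, each joined to the next by one catenoidal neck, except for one pair, which is joined by two. The heights of the leaves trace out half an oscillation in the potential well $-A$. Since this well is degenerate, small oscillations are slow, and $k$ must be large.

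Gluing along catenoidal necks is a well-developed technique. We draw on the use of Green's functions by Kapouleas & McGrath [5], the stacks of Wiygul [24], the variational treatment of the necks by Chu & Stern [4], and Traizet's configurations [16], where the pattern of one, two and one necks already appears. What is new here is that the number of leaves is itself the large parameter, and that no symmetry or non-degeneracy is assumed. The function $A$ may vanish to infinite order about its maximum, be constant over an interval, or oscillate infinitely often.

## 2 - Stable minimal spheres.

**2.1 - Slabs.** We first describe the metric near a stable minimal sphere.

**Lemma 2.1.1**

*Every stable minimal sphere $\Sigma$ is an interior leaf of a slab in which every minimal surface that is a small graph over $\Sigma$ is a leaf. In any slab, a minimal leaf is stable if and only if $A''\geq0$ there.*

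**Proof:** Let $\varphi>0$ be the first eigenfunction of the Jacobi operator of $\Sigma$. The other eigenvalues are positive. By the implicit function theorem, for all small $t$, there is therefore a unique small function $u_t$ with $\int u_t\varphi=t$ whose graph has mean curvature a constant multiple of $\varphi$. At $t=0$, $\partial_tu_t$ is a positive multiple of $\varphi$, so these graphs foliate a neighbourhood of $\Sigma$. Identifying them along orthogonal trajectories yields (1.1).

The Jacobi operator of a minimal leaf sends the positive function $\phi$ to $A''w/\phi$. Its first eigenvalue thus has the sign of $A''$. $\square$

**Lemma 2.1.2**

*There exists $v_0>0$ such that every connected domain of volume less than $v_0$ which is bounded by stable minimal spheres has exactly two boundary components. Each is a normal graph over the other, of $C^2$ norm tending to zero with the volume.*

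**Proof:** By Schoen's estimate [12], stable minimal spheres have uniformly bounded curvature, so that nearby disjoint sheets are almost parallel. Every inward normal geodesic therefore meets the boundary again, almost orthogonally, after a short distance, since otherwise the domain would contain a ball of definite size. The domain is thus a thin interval bundle. Since $\mathbb{RP}^2$ does not embed in $\mathbb S^3$, this bundle is trivial. $\square$

In particular, every ball bounded by a stable minimal sphere has volume at least $v_0$, and every nested sequence of stable minimal spheres converges smoothly to a stable minimal sphere.

The *plateau* of a stable minimal sphere $\Sigma$ is the largest slab containing $\Sigma$ all of whose leaves are minimal. It may reduce to $\Sigma$. By Lemmas 2.1.1 and 2.1.2, it is compact and lies in the interior of a larger slab.

**2.2 - The dichotomy.**

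**Theorem 2.2.1**

*Every metric over $\mathbb S^3$ has a core or a crest.*

**Proof:** Suppose that it has neither. We first claim that, in the slab of any stable minimal sphere $\Sigma$, $A$ is monotone on each side of $\Sigma$ near $\Sigma$.

Otherwise, $A'$ changes sign infinitely often on one side. Arbitrarily close to $\Sigma$, there is then an interval over which $A$ attains its maximum only in the interior. Since there is no crest, $A''<0$ at such a maximum. The nearest zeroes of $A'$ on either side of it are stable leaves, and they bound a thin shell. By the curvature estimate, a stable minimal sphere inside this shell is a small graph over $\Sigma$, hence a leaf. The only minimal leaf inside the shell is unstable, so the shell is a core. This proves the claim.

Each side of each plateau is thus either *contracting* or *expanding*, according to whether $A$ increases or decreases away from the plateau. Since there is no crest, at least one side is contracting.

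Let $\mathcal C$ be the set of compact, connected domains each of whose boundary components is the end of a plateau whose adjacent side lies in the domain and is contracting. It contains $\mathbb S^3$. Suppose that $\Omega\in\mathcal C$ contains a stable minimal sphere in its interior. By the maximum principle, its plateau also lies in the interior, and the part of $\Omega$ on a contracting side of this plateau is a smaller element of $\mathcal C$. A minimal element of $\mathcal C$ therefore has no interior stable minimal sphere. Since $A$ is monotone near its boundary, any zero of $A'$ there would be a stable leaf, so such an element is a core.

It remains to find a minimal element. Choose a decreasing sequence $(\Omega_n)$ in $\mathcal C$ such that the volume of $\Omega_{n+1}$ is within $1/n$ of the infimum over all elements of $\mathcal C$ contained in $\Omega_n$. Each complementary ball has volume at least $v_0$, so after finitely many steps no such balls appear or merge. Each boundary component then converges smoothly.

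If a component is not eventually constant, then its terms are eventually leaves on the outer side of its limit, and this side is expanding. The inner side of the plateau of the limit is therefore contracting. This plateau does not reach the limit of another component, as it would then either have two expanding sides or contradict the definition of $\mathcal C$. Removing these plateaus from $\bigcap\Omega_n$ and taking the closure yields a minimal element of $\mathcal C$. This is a contradiction. $\square$

## 3 - Tori in cores.

**3.1 - Closing up the core.** We use the results reviewed in Appendix A, and in particular the family $\Psi$ of Theorem A.2.1, whose parameter space $Y$ is $9$-dimensional. Area is denoted by $|\cdot|$. Throughout this chapter, $\Omega$ is a core whose interior contains only finitely many minimal tori $T_1,\dots,T_n$.

**Lemma 3.1.1**

*There exist a metric $h$ over $\mathbb S^3$ and a number $L_0>\max_Y|\Psi|_h$ such that the set $\mathcal M$ of $h$-minimal spheres and tori of area at most $L_0$ is finite, and*

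*(1) each element of $\mathcal M$ is one of the $T_i$, a non-degenerate unstable sphere, or a non-degenerate torus of index at least $10$;*

*(2) for $m\geq2$, no element of $\mathcal M$ has $m$ times the area of a sphere in $\mathcal M$; and*

*(3) every sphere in $\mathcal M$ meets every element of $\mathcal M$.*

**Proof:** We first replace each complementary ball of $\Omega$ by a long end. Near its boundary, orient the slab outwards, with the boundary at $t=0$, and write $g_t=e^f\gamma_t$, where $\gamma_t$ has area form $d\mu_0$. Then $\partial_tf<0$ for $t<0$, and $f=\partial_tf=0$ at $t=0$.

Extend $\phi$ and $\gamma_t$ smoothly to $t\geq0$, preserving the area form, so that for $t\geq1$, $\phi=1$ and $\gamma_t$ is a fixed metric of constant curvature. Extend $f$ by zero over $[0,R]$. Beyond $R$, let $f$ be a strictly decreasing function of $t$ which closes the end up smoothly. This yields a $C^{1,1}$ metric $h_0$ over $\mathbb S^3$ in which the leaves with $0\leq t\leq R$ are minimal.

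Now modify $f$ over $t\geq-\delta$ to obtain smooth metrics $h_\delta$ with $\partial_tf<0$ throughout each end. We choose these to converge to $h_0$ in $C^1$, and smoothly away from $t=0$. By the maximum principle, no $h_\delta$-minimal surface is contained in one of the foliated balls.

Stable surfaces in positive scalar curvature have bounded intrinsic radius (see [13]). We may therefore fix $R$ so large that every minimal surface crossing $\{1\leq t\leq R-1\}$ contains ten disjoint unstable regions. Fix also $L_0>\max_Y|\Psi|_{h_0}$.

Let $S_\delta$ be $h_\delta$-minimal surfaces of area at most $L_0$ and index at most $9$. They do not reach $t=R-1$. As $\delta$ tends to zero, a subsequence converges, as varifolds and in the Hausdorff sense, to a stationary integral varifold with connected support. If this support meets $\{t\geq0\}$, consider the highest leaf that it meets. This leaf is minimal, and the metric is smooth on its lower side. By White's maximum principle [23], it is a connected component of the support, and thus the whole support. But then $S_\delta$ lies in a foliated ball, which is absurd.

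It follows that, for small $\delta$, all such surfaces lie in the part of the interior of $\Omega$ where $h_\delta=g$. Fix such a $\delta$. Among $h_\delta$-minimal surfaces of area at most $L_0$, there is then no stable sphere, and every torus of index at most $9$ is one of the $T_i$.

By [20] and [14], a sequence of minimal spheres or tori of bounded area subconverges either smoothly or to a multiple of a stable sphere. The second case is now excluded, for $h_\delta$ and for all nearby metrics. There is thus a closed neighbourhood $N$ of $\bigcup T_i$, over which $h_\delta=g$, containing no other minimal sphere or torus of area at most $L_0$. Furthermore, the conclusion of the preceding paragraph persists under small perturbations supported outside $N$.

White's bumpy metrics theorem [22] holds for such perturbations and for surfaces not contained in $N$, since a non-zero Jacobi field cannot vanish over an open set. We may therefore make all these surfaces non-degenerate. By compactness, $\mathcal M$ is then finite and satisfies (1). A small conformal change near one point of a sphere, with vanishing normal derivative along it, changes the area of this sphere alone. This yields (2).

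Finally, if a sphere in $\mathcal M$ were disjoint from another element, then minimising its area by isotopies in the region between them would yield, by [11], a stable minimal sphere of area at most $L_0$. This proves (3). $\square$

**3.2 - Deformations.** We now work with the metric $h$. A *collapse* of a ball $B_r$ is a smooth family $(c_s)_{s\in[0,1]}$ of uniformly Lipschitz maps of $\mathbb S^3$, equal to the identity for $s=0$ and outside $B_{2r}$. These maps are diffeomorphisms for $s<1$, while $c_1$ sends $\overline B_r$ to its centre and is a diffeomorphism elsewhere.

A *deformation* of a Simon–Smith family is obtained by applying finitely many isotopies and collapses, for times depending continuously on the parameter. The result is again a Simon–Smith family, homotopic to the first. Deformations do not increase genus.

For a punctate surface of genus one, let $\mathcal H\cong\mathbb Z^2$ be the first homology group of its smooth part, modulo the kernel of the intersection form. In a family of genus at most one, the members of genus one form an open set, over which $\mathcal H$ is a local system. Deformations preserve this local system over those members which retain their genus.

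**Lemma 3.2.1**

*Let $\Sigma$ be a smooth sphere and choose $N,\varepsilon>0$. There exists $r>0$ with the following property. Consider a family of genus at most one over a complex of dimension at most $9$, whose members have at most $N$ punctures, and are all $r$-close to $\Sigma$ or all of area less than $r$. Then there is a deformation to a family of genus zero which alters each member only over a subset whose area remains less than $\varepsilon$.*

**Proof:** Let $r_1$ be small. By Theorem A.2.2, each member has genus zero outside some ball of radius $r_1$. Add to this ball the balls of radius $r_1$ about its punctures. All nearby members then have genus zero outside the doubles of these $N+1$ balls.

Refine the resulting cover of the complex into ten classes, each consisting of disjoint open sets. Choose subordinate cut-off functions, at least one of which equals $1$ at each point. Treating the classes in turn, collapse the associated balls for the times given by these functions. At each step, multiply the radius by $10$, so that the ball being collapsed contains the image of the original one.

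Every member now has genus zero. It has undergone at most $10(N+1)$ collapses, all supported in balls of radius $C(N)r_1$. Its area in these balls is as small as we wish, provided that $r_1$, and then $r$, are small. $\square$

**Lemma 3.2.2**

*Let $T$ be a smooth torus. If the members of a family of genus at most one are sufficiently close to $T$, then they all have genus one, and $\mathcal H$ is trivial.*

**Proof:** Let $(\theta_1,\theta_2,s)$ be coordinates on a tubular neighbourhood of $T$. Consider the annuli $\{\theta_i=\text{const},\ s_-\leq s\leq s_+\}$, where $s_-<0<s_+$ are bounded away from $0$. A member $S$ has small area away from $T$, and its two sides are close in volume to those of $T$. For most such annuli, the two boundary circles therefore miss $S$ and lie on the expected sides of it. A generic such annulus cuts out an oriented cycle in the smooth part of $S$.

Two cycles with the same $i$ have intersection number $0$. Two cycles with different $i$ have intersection number equal to that of $S$ with a segment joining its two sides, namely $\pm1$, with sign independent of all choices. They thus define a canonical basis of $\mathcal H$, which is locally constant in families. $\square$

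Define the *height* of a family to be the supremum of the areas of its members of genus one.

**Lemma 3.2.3**

*Let $\Phi$ be a family of genus at most one over a subcomplex $X$ of $Y$, of height less than $L'\leq L_0$. Either $\Phi$ deforms to a family of genus zero, or there exist $L<L'$, equal to the area of an element of $\mathcal M$, and subcomplexes $X'$ and $U$ covering $X$, such that, after a deformation,*

*(1) the height over $X'$ is less than $L$; and*

*(2) each member over $U$ is as close as we wish to some $T_i$ of area $L$.*

**Proof:** Choose a subcomplex $K$, over which all areas are less than $L'$, containing the closure of the genus one set in its interior. A deformation over $K$ can be cut off among members of genus zero, so it suffices to work over $K$. Let $L$ be the width of $\Phi|_K$. If $L=0$, we apply Lemma 3.2.1.

Suppose that $L>0$. By Lemma 3.1.1(3), every element of $\mathcal W_L$ is connected. By Theorem A.1.1(1), $L$ is the area of an element of $\mathcal M$. By Lemma 3.1.1(2), every element of $\mathcal W_L$ then has multiplicity one. Let $a(y):=|\Phi(y)|$. By Theorem A.1.1(2), we may suppose that, whenever $a(y)\geq L-\vartheta$, $\Phi(y)$ is $r$-close to some $\Sigma\in\mathcal W_L$. We treat each $\Sigma$ separately.

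If $\Sigma$ is not one of the $T_i$, let $(F_v)$ be as in Theorem A.2.3. There exists $c>0$ such that, for all small $r$, the function $v\mapsto|F_v\Phi(y)|$ is concave and is at most $L-2c$ when $|v|=1$. Denoting by $G(y)$ its gradient at $0$, we have
$$|F_v\Phi(y)|\leq a(y)+G(y)\cdot v. \tag{3.1}$$

Suppose that $\Sigma$ is a sphere. By Theorem A.2.3, $G\neq0$ wherever $a<L$. Let $\zeta_1$ be a cut-off function supported in $[L-\vartheta,L-\vartheta/4]$ and equal to $1$ over $[L-3\vartheta/4,L-\vartheta/2]$. Let $\zeta_2$ vanish below $L-3\vartheta/4$ and equal $1$ above $L-\vartheta/2$. Apply the deformation of Lemma 3.2.1 for time $\zeta_2(a)$, and then apply $F_v$ with $v=-\zeta_1(a)G/|G|$. Members with $a\geq L-\vartheta/2$ now have genus zero. By (3.1), those with $a\leq L-3\vartheta/4$ have not gained area. For small $\varepsilon$, the others have area at most $L-c$.

Suppose that $\Sigma$ is a torus of index at least $10$. Since $K$ has dimension at most $9$, there is a nowhere vanishing $G'$ with $|G-G'|<\vartheta/4$. Apply $F_v$ with $v=-\zeta(a)G'/|G'|$, where $\zeta$ vanishes below $L-\vartheta$ and equals $1$ above $L-\vartheta/2$. By (3.1), all areas are now at most $\max(L-\vartheta/4,L-2c)$.

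Finally, let $U$ be a small subcomplex containing in its interior those parameters with $a\geq L-\vartheta/2$ whose members are close to some $T_i$. Let $X'$ be the closure of its complement. $\square$

**Proof of Theorem 1.2.1:** Suppose that $n\leq4$. Apply Lemma 3.2.3 repeatedly, starting from $\Psi$ and passing each time to $X'$. The levels $L$ decrease strictly through a finite set, so the process stops. The set $U$ is non-empty at most four times. Thus
$$Y=X_\infty\cup U_1\cup U_2\cup U_3\cup U_4,$$
where $\Psi$ deforms to a family of genus zero over $X_\infty$, and to a family close to the $T_i$ over each $U_l$.

By Theorem A.2.1(3), $\lambda^5$ vanishes over $X_\infty$. By Lemma 3.2.2, $\Psi$ has genus one over $U_l$, and $\mathcal H$ is trivial there. By Theorem A.2.1(2), every loop in $U_l$ is therefore homotopic to a loop of Clifford tori with trivial monodromy.

However, the fundamental group $\mathbb Z_2^2$ of the space of Clifford tori acts faithfully on $\mathcal H$. Indeed, the four components of the stabiliser of a Clifford torus in $\mathrm{SO}(4)$ act by plus or minus the identity, and by plus or minus the exchange of the two circles. Every loop in $U_l$ is thus contractible in $Y$, so that $\alpha$ and $\beta$ vanish over $U_l$. Hence $\lambda^5\alpha^2\beta^2=0$, contradicting Theorem A.2.1(1). $\square$

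## 4 - Stacks.

**4.1 - The parameter space.** Fix a crest whose maximum is at $t=0$, and denote $V:=A(0)-A$. Then $V\geq0$, and $V$ vanishes to order at least $4$ at $0$.

We choose, in this order, a large constant $M$, a small constant $\sigma$ and a much smaller constant $\eta$. We then let $\epsilon$ tend to zero. Constants $c$ and $C$ do not depend on $\epsilon$. The symbol $\asymp$ denotes comparability with constants depending only on the crest. We write $\epsilon^{\kappa-}$ for $\epsilon^{\kappa-C\sigma}$, where $C$ is an absolute constant.

Denote $\epsilon_1:=\epsilon^{1+2\eta}$. Moving away from $0$ in either direction, let $b_\pm$ and $c_\pm$ be the first points at which $V=\epsilon_1$ and $V=\epsilon$ respectively. Let $a_\pm$ be the first points at or beyond $b_\pm$ at which either $V'=0$ or $V=\epsilon$. In particular, $V$ is monotone over $[a_-,b_-]$ and over $[b_+,a_+]$.

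Denote $\ell:=c_+-c_-$, so that $c\epsilon^{1/4}\leq\ell\leq C$. Interpolating between the bound $V\leq\epsilon$ and a bound on a sufficiently high derivative of $V$, we obtain, over $[c_-,c_+]$,
$$|V^{(n)}|\leq\epsilon^{1-\eta}\ell^{-n}\quad(1\leq n\leq4),\qquad\text{and hence}\qquad V(t)\leq\epsilon^{1-\eta}(t/\ell)^4. \tag{4.1}$$
In particular, $V'$, $V''$ and $V'''$ are $O(\epsilon^{1/5})$, and $|b_\pm|\geq\ell\epsilon^\eta$. Define
$$k:=\lceil\ell\epsilon^{-1/2-3\eta}\rceil,\qquad\Lambda:=\epsilon^{-8\eta},\qquad d_{\min}:=e^{-\Lambda},\qquad d_{\max}:=\epsilon^{1/5},$$
$$\rho_1:=\epsilon^\sigma,\qquad\rho_2:=\rho_1^4,\qquad\rho_3:=\rho_1^5.$$

A *configuration* $p$ consists of the heights $t_1<\dots<t_k$ of $k$ *sheets* and the positions $x_m\in\mathbb S^2$ of $k$ *necks*. The $j$'th *gap* is $d_j:=t_{j+1}-t_j$, and the $m$'th neck lies in the gap $j(m)$. The gap $j_0:=\lfloor k/2\rfloor$ contains two necks, called the *twins*. Every other gap contains one.

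Two necks which meet a common sheet form a *link*. A link is *ordinary* whenever neither neck is a twin. Let $\mathcal P$ be the set of configurations such that

(P1) $a_-\leq t_1$ and $t_k\leq a_+$;

(P2) $d_{\min}\leq d_j\leq d_{\max}$ and $d_j\leq Md_{j\pm1}$; and

(P3) links containing no twin, one twin and two twins have lengths at least $\rho_1$, $\rho_2$ and $\rho_3$ respectively.

Ordinary links are measured in the metric $g_{t_j}$ of their common sheet. The others are measured in a fixed round metric. We denote $\Lambda_j:=\log(1/d_j)\leq\Lambda$.

**4.2 - The reduced energy.** Over the leaf of height $t_j$, let $G_j$ be the Green's function defined by
$$-\operatorname{div}(\phi^2\nabla G_j(x,\cdot))=\delta_x-w,\qquad\int G_j(x,\cdot)\,w\,d\mu_{t_j}=0.$$
It is symmetric. Near the diagonal, it equals $-\gamma_j(x,y)\log|x-y|+\Gamma_j(x,y)$, where $\gamma_j$ and $\Gamma_j$ have as many derivatives as we wish, and $\gamma_j(x,x)=1/(2\pi\phi^2)$. We interpret $G_j(x,x)$ as $\Gamma_j(x,x)$.

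Let $\iota_{jm}$ equal $1$ if $j(m)=j$, $-1$ if $j(m)=j-1$, and $0$ otherwise. Given *fluxes* $q_m>0$, denote
$$\phi_m:=\phi(x_m,t_{j(m)}),\qquad\tau_m:=\frac{q_m}{2\pi\phi_m},\qquad v_j:=\sum_m\iota_{jm}q_mG_j(x_m,\cdot),\qquad B_{jm}:=v_j(x_m).$$
Define
$$F(p,q):=\sum_m\Big[q_md_{j(m)}-\frac{q_m^2}{2\pi\phi_m^2}\Big(\log\frac2{\tau_m}+\frac12\Big)\Big]-\frac12\sum_{j,m,n}\iota_{jm}\iota_{jn}q_mq_nG_j(x_m,x_n). \tag{4.2}$$
With $j=j(m)$, the equation $\partial F/\partial q_m=0$ reads
$$d_j=\frac{2\tau_m}{\phi_m}\log\frac2{\tau_m}+B_{jm}-B_{j+1,m}. \tag{4.3}$$
Since $G_j(x_m,x_n)=O(\sigma\Lambda_j)$, this system is diagonally dominant. By the contraction mapping theorem, it has a unique solution $q(p)$ with $q_m=(1+O(M\sigma))\pi\phi_m^2d_j/\Lambda_j$. Let $Q_j$ be the sum of the fluxes in the $j$'th gap, and let $W(p):=F(p,q(p))$. Then
$$Q_j\asymp\frac{d_j}{\Lambda_j},\qquad W=\sum_m\Big(\frac12q_md_{j(m)}-\pi\tau_m^2\Big)\asymp\sum_jQ_jd_j. \tag{4.4}$$
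The first derivatives of $W$ are those of $F$ with $q$ held fixed. By (4.2), necks in adjacent gaps repel one another, and the twins attract one another.

For a tangent vector $\dot p$ to $\mathcal P$, denote
$$|\dot p|_j:=|\dot t_j|+|\dot d_j|/d_j+\sum_{j(m)=j}|\dot x_m|.$$
The rest of this chapter proves

**Theorem 4.2.1**

*For small $\epsilon$, there exists a smooth function $E:\mathcal P\to\mathbb R$ such that each interior critical point $p$ of $E$ yields a minimal torus of area $E(p)$ in the crest. Furthermore,*
$$E=kA(0)-\sum_jV(t_j)+W+R, \tag{4.5}$$
*where*
$$|R|\leq\epsilon^{1/50}\sum_jQ_j^2,\qquad|dR(\dot p)|\leq\epsilon^{1/50}\sum_jQ_j^2|\dot p|_j, \tag{4.6}$$
*and, whenever $\dot p$ fixes all heights,*
$$|d^2R(\dot p,\dot p)|\leq\epsilon^{1/50}\sum_jQ_j^2|\dot p|_j^2. \tag{4.7}$$

**4.3 - Approximate solutions.** Near the $m$'th neck, with $j=j(m)$ and $\tau=\tau_m$, let $z$ be normal coordinates of $g_{t_j}$ about $x_m$, and let
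$$\zeta:=\phi_m(t-t_j-B_{jm})-\tau\log(2/\tau).$$
Consider the catenoid $(z,\zeta)=\tau(e^{i\theta}\cosh s,s)$. By (4.3), its two ends agree, to leading order, with the graphs of $t_j+v_j$ and $t_{j+1}+v_{j+1}$.

Let $S_0$ be the surface which coincides with this catenoid over $|z|\leq\tau^{3/4}$, coincides with these graphs outside the discs $|z|\leq2\tau^{3/4}$, and is interpolated by a cut-off function in between. It is connected and has Euler characteristic $2k-2k=0$, so it is a torus.

It is also embedded. Indeed, necks in adjacent gaps bend the sheets $j$ and $j+1$ away from one another, up to an error $O(MQ_j)$. Outside their own discs, the necks of the $j$'th gap reduce the separation of these sheets by at most $(3/4+O(M\sigma))d_j$. The sheets are thus ordered, with separation at least $d_j/5$ away from the necks which join them.

Let $r$ equal $|z|$ near each neck and be comparable to the distance to the nearest neck elsewhere on each sheet. The metric $r^{-2}g$ over $S_0$ has uniformly bounded geometry, and all Hölder norms are taken with respect to it. The $j$'th *layer* consists of the $j$'th sheet and the necks above it. The top sheet is included in the last layer.

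A sequence $\omega_j>0$ is an *admissible weight* whenever consecutive terms have ratio at most $M^{10}$. Let $\|u\|_\omega$ be the supremum over $j$ of $\omega_j^{-1}$ times the $C^{2,1/2}$ norm of $u$ over the $j$'th layer. Define $\|f\|_\omega'$ likewise, using the $C^{0,1/2}$ norm of $r^2f$. Observe that $Q$ is admissible.

Let $\mathbf n$ be a transverse vector field over $S_0$ which equals the euclidean normal of the catenoid for $r\leq\tau^{7/8}/2$ and equals $\pm\partial_t/\phi$ for $r\geq\tau^{7/8}$. We suppress these signs. Let $\mathcal A(u)$ be the area of the surface obtained by displacing $S_0$ by $u\mathbf n$, and define $\mathcal N(u)$ by
$$d\mathcal A(u)\xi=\int\mathcal N(u)\,\xi\,d\mu.$$
Here $d\mu$ is $d\mu_{t_j}$ over the graphical parts, interpolated to the area form of the catenoid. The operator $\mathcal L:=d\mathcal N(0)$ is symmetric.

Let $Y_j$ be the function $w/\phi$ over the $j$'th sheet, cut off over the annuli $\tau^{3/4}\leq r\leq2\tau^{3/4}$. Let $Z_m:=\tau_m^{-2}\chi(s)\operatorname{sech}(s)\,e^{i\theta}$, where $\chi$ is a fixed, even bump function. Let $\mathcal K$ be the $3k$-dimensional space spanned by the $Y_j$ and the real and imaginary parts of the $Z_m$.

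**Lemma 4.3.1**

*(1) With $\lambda_j^0:=A'(t_j)+Q_{j-1}-Q_j$ and $Q_0=Q_k=0$,*
$$\Big\|\mathcal N(0)-\sum\lambda_j^0Y_j\Big\|_Q'\leq\epsilon^{1/10-}.$$

*(2) Up to an operator of norm $\epsilon^{1/20-}$, $-r^2\mathcal L$ coincides with $\partial_s^2+\partial_\theta^2+2\operatorname{sech}^2s$ over $r\leq\tau^{1/2}$, and with $r^2\phi^{-1}\operatorname{div}(\phi^2\nabla(\,\cdot\,/\phi))$ over $r\geq\tau^{7/8}$.*

*(3) For small $\|u\|_Q$ and admissible $\omega$,*
$$\|(d\mathcal N(u)-\mathcal L)\xi\|_\omega'\leq C\|u\|_Q\|\xi\|_\omega.$$

**Proof:** Over the catenoid, the metric is euclidean up to $O(r+\tau\Lambda)$, with bounded Christoffel symbols. Thus $r^2\mathcal N(0)=O(r^2+\tau r+\tau^2\Lambda)=O(\tau^{3/2})$ there. Over the gluing annuli, the two graphs differ, together with their scaled derivatives, by
$$O(\tau^3r^{-2}+\epsilon^{0-}\tau r)=O(\tau^{3/2}).$$

The graph of $t_j+v$ has area
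$$\int\sqrt{1+\phi^2|\nabla v|^2}\,d\mu_{t_j+v}, \tag{4.8}$$
where all coefficients are evaluated at height $t_j+v$. By (1.1), its Euler–Lagrange expression is $A'(t_j)w-\operatorname{div}(\phi^2\nabla v)$, with coefficients now evaluated at height $t_j$, up to terms of size
$$(|A'|+|A''|)|v|+(|v|+|\nabla v|^2)(|\nabla v|+|\nabla^2v|)+|\nabla v|^2.$$
For $v=v_j$, the main term is $\lambda_j^0w$. Since $v_j=O(\tau\Lambda)$, $r\geq\tau^{3/4}$ and $A',A''=O(\epsilon^{1/5})$, the product of $r^2$ with the other terms is $O(\tau^{3/2}+\epsilon^{1/5-}\tau)$. Since $\tau\leq\epsilon^{1/5}$, this proves (1).

The same expansions prove (2), the largest error being the squared slope $\tau^{1/4}$ at $r=\tau^{7/8}$. Finally, (3) follows upon rescaling by $r^{-1}$, since $r\geq\tau$. $\square$

**4.4 - The linear problem.**

**Lemma 4.4.1**

*For all $f$, there exists a unique $u\perp\mathcal K$ such that $\mathcal Lu-f\in\mathcal K$. For every admissible weight, $\|u\|_\omega\leq\epsilon^{0-}\|f\|_\omega'$.*

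**Proof:** The problem is Fredholm of index zero, so it suffices to prove the estimate. Denote $\Theta:=\|f\|_\omega'+\epsilon^{1/40}\|u\|_\omega$. Over the $j$'th layer, we write $\approx$ for equality up to $\epsilon^{0-}\Theta\omega_j$. Restricting the equation to where $r$ is comparable to $1$ or to $\tau$ shows that the coefficients of $Y_j$ and $Z_m$ are at most $C(\|u\|_\omega+\|f\|'_\omega)\omega_j$. By Lemma 4.3.1(2), we may replace $\mathcal L$ by its two models.

Consider first a neck, over $r\leq\tau^{1/2}$. We separate variables in $\theta$. The modes of order at least $2$ are coercive, so their homogeneous parts decay exponentially away from the boundary. In the modes of order $1$, the only bounded homogeneous solution is $\operatorname{sech}s$, and a non-zero multiple of $Z_m$ on the right-hand side forces growth like $e^{|s|}$. The coefficient of $Z_m$ is thus $\approx0$, and the condition $u\perp Z_m$ eliminates $\operatorname{sech}s$. Since $\tau^{1/8}\leq\epsilon^{1/40}$, it follows that, over $r\leq\tau^{5/8}$,
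$$u\approx\alpha_m\tanh s+\beta_m(1-s\tanh s).$$
In particular, over the two annuli $\tau^{7/8}\leq r\leq\tau^{5/8}$,
$$u\approx\pm\alpha_m+\beta_m(1-\log(2r/\tau)). \tag{4.9}$$

Consider now the $j$'th sheet, and the function
$$\tilde u:=u/\phi-2\pi\sum_m\beta_m\phi_mG_j(x_m,\cdot),$$
where the sum is over the necks meeting this sheet. By (4.9), $\tilde u$ is $\approx$ constant over each annulus. Extend it across each disc by this constant, using a cut-off function. Then $\operatorname{div}(\phi^2\nabla\tilde u)$ is a multiple of $w$ plus a function $f'$, supported in $r\geq\tau^{7/8}$, with $r^2f'\approx0$. Since $u\perp Y_j$, $\int\tilde uw\approx0$. Since $r^{-2}$ has integral $O(\Lambda)$ over this region, Green's formula yields $\tilde u\approx0$.

Comparing this with (4.9) on the two sheets meeting the $m$'th neck, and adding the results, we obtain
$$\Lambda_j|\beta_m|\leq C\sigma\Lambda_j\max_n|\beta_n|+\epsilon^{0-}\Theta\omega_j.$$
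Here $n$ ranges over $m$ and the necks linked to it, and $C$ depends only on the crest. Since $\sigma$ is small compared with $M^{-10}$, taking the weighted supremum yields $\beta_m\approx0$. Thus $\alpha_m\approx0$, and $u\approx0$ everywhere. By the Schauder estimates, $\|u\|_\omega\leq\epsilon^{0-}\Theta$, and the result follows. $\square$

**4.5 - The reduction.** We now prove the main result of this chapter.

**Proof of Theorem 4.2.1:** By Lemmas 4.3.1 and 4.4.1 and the contraction mapping theorem, there exists $u_p$, depending smoothly on $p$, such that
$$u_p\perp\mathcal K,\qquad\mathcal N(u_p)\in\mathcal K,\qquad\|u_p\|_Q\leq\epsilon^{1/10-}. \tag{4.10}$$
Since $u_p=o(\tau)$, the corresponding torus $S_p$ is embedded. Define $E(p):=|S_p|$.

*The expansion.* Since $u_p\perp\mathcal K$,
$$E-\mathcal A(0)=\int_0^1\!\!\int\Big(\mathcal N(\nu u_p)-\sum\lambda_j^0Y_j\Big)u_p\,d\mu\,d\nu.$$
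The $j$'th layer contributes $O(\epsilon^{1/5-}Q_j^2)$ to this integral.

To compute $\mathcal A(0)$, cut $S_0$ along the circles $r=r_m:=\tau_m^{3/4}$. The following formulae hold up to $O(\epsilon^{1/20-}Q_j^2)$. The $m$'th neck has area
$$2\pi r_m^2+2\pi\tau_m^2\big(\log(2r_m/\tau_m)-1/2\big).$$
By (4.8), the $j$'th sheet has area
$$A(t_j)-\sum\pi r_m^2+\frac12\int_{r\geq r_m}\phi^2|\nabla v_j|^2.$$
The term linear in $v_j$ is absent because $\int v_jw=0$. Integrating by parts and using (4.3), the $m$'th neck contributes
$$\frac12q_md_{j(m)}-2\pi\tau_m^2\log(2r_m/\tau_m)$$
to the sum of these Dirichlet integrals. Adding these terms and applying (4.4), we obtain (4.5), where $R=\sum R_j$ and $R_j=O(\epsilon^{1/20-}Q_j^2)$.

*The derivatives.* Given $\dot p$, denote $\|\dot p\|_j:=\max_lM^{-3|l-j|}|\dot p|_l$. The weights $Q_j\|\dot p\|_j$ and $Q_j\|\dot p\|_j^2$ are admissible. By diagonal dominance in (4.3), $\dot q_m/q_m=O(\epsilon^{0-}\|\dot p\|_j)$.

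Identify nearby surfaces $S_0$ by diffeomorphisms which preserve normal polar coordinates about each $x_m$ over $\tau^{1/2}\leq r\leq c\rho_3$, rescale $s$ inside this region, and are the identity over $r\geq2c\rho_3$. In the metric $r^{-2}g$, these move at rate $O(\epsilon^{0-}\|\dot p\|_j)$.

Each error term in Lemma 4.3.1 and in the expansion of $\mathcal A(0)$ depends only on the heights, positions and fluxes of neighbouring layers. It is a product of smooth, bounded functions with the small factors displayed above, namely powers of $r$, $\tau$ and $\tau/r$, and $A'$ or $A''$. Differentiation therefore multiplies its bound by at most $\epsilon^{0-}\|\dot p\|_j$. Here we use that $A'''$ is as small as $A'$ and $A''$. The same holds for a second differentiation when the heights are fixed.

Differentiating (4.10) and applying Lemma 4.4.1 with the above weights shows that this also holds for $u_p$, and hence for $R_j$. Finally, since consecutive $Q_j^2$ have ratio at most $CM^2$,
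$$\sum Q_j^2\|\dot p\|_j^i\leq C\sum Q_j^2|\dot p|_j^i\qquad(i=1,2).$$
This proves (4.6) and (4.7).

*The critical points.* Let $\xi$ be the variation of $u_p$ which has the same normal velocity as the variation of $S_p$ along $\dot p$. Then $dE(\dot p)=\int\mathcal N(u_p)\xi$. Using $\int v_jw=0$ for the first relation, and the rotational symmetry of the catenoid for the second, the preceding estimates yield
$$\int Y_j\xi=(1+o(1))\dot t_j+O(\epsilon^{1/50}Q_j\|\dot p\|_j),\qquad\int Z_m\xi=c\,\dot x_m+O(\epsilon^{1/50}\|\dot p\|_j),$$
where $c\neq0$. If $\xi\perp\mathcal K$, then $|\dot p|_j\leq C\epsilon^{1/50}\|\dot p\|_j$ for all $j$, so that $\dot p=0$. Since $\mathcal P$ and $\mathcal K$ both have dimension $3k$, the pairing of $\dot p$ with $\mathcal K$ is non-degenerate. As $\mathcal N(u_p)\in\mathcal K$, the vanishing of $dE$ implies that of $\mathcal N(u_p)$. This completes the proof. $\square$

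## 5 - Critical points of the reduced energy.

**5.1 - The min-max point.** In this chapter, we show

**Theorem 5.1.1**

*For all small $\epsilon$, $E$ has an interior critical point with $E>kA(0)$.*

Since $k$ tends to infinity as $\epsilon$ tends to zero, this yields Theorem 1.2.2. We will find a critical point of a penalised function, and then show that no penalty acts on it.

To each inequality in (P1), (P2) and (P3) we associate a *barrier*. This is a smooth, non-negative, monotone function of the relevant height, gap, ratio of gaps or length, which tends logarithmically to $+\infty$ as equality is approached. It vanishes outside a margin, which is a distance $d_{\min}$ for (P1) and a factor of $2$ for (P2) and (P3). A barrier is *active* wherever its derivative is non-zero. The two barriers of (P1) are called *walls*.

Let $\mathcal B$ be the sum of all barriers. Let $D$ be a smooth, non-increasing function of the distance between the twins, equal to $k\epsilon$ up to $3\rho_3$ and to $0$ beyond $4\rho_3$. For $\delta>0$, define
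$$E_\delta:=E-D+\delta\mathcal B.$$
This function is proper and bounded below over the interior of $\mathcal P$.

**Lemma 5.1.2**

*$E_\delta$ has a critical point of Morse index at most $3$ at which*
$$k\epsilon^{1+15\eta}\leq E_\delta-kA(0)\leq k\epsilon^{1+6\eta}. \tag{5.1}$$

**Proof:** We define a $3$-cell of configurations. The heights are equally spaced, and $(t_1,t_k)$ ranges over the triangle
$$t_1\geq a_-+d_{\min},\qquad t_k\leq a_+-d_{\min},\qquad t_k-t_1\geq\ell\epsilon^{5\eta}.$$
Let $x_1$ and $x_2$ be the positions of the twins, and let $y$ and $y'$ be those of the necks in the gaps $j_0\pm1$. Place $y$ and $y'$ at opposite poles, and let the remaining necks alternate between the poles. Fix $x_1$ on the equator, and let $x_2$ travel round the equator, starting and ending at distance $3\rho_3$ from $x_1$.

Over this cell, $\mathcal B=0$ and $W+R\leq(t_k-t_1)^2/k\leq k\epsilon^{1+6\eta}$. Furthermore, $E_\delta-kA(0)\leq k\epsilon^{1+16\eta}$ over its boundary. This is clear when $t_k-t_1=\ell\epsilon^{5\eta}$, and at the two ends of the path of $x_2$, where $D=k\epsilon$. Over the other two faces, by (4.1), a proportion $c\epsilon^{3\eta}$ of the sheets have $V\geq\epsilon_1/2$, so that $\sum V(t_j)\geq ck\epsilon^{1+5\eta}$.

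Identifying $\mathbb S^2$ with the Riemann sphere, the cross-ratio
$$\varkappa:=\frac{(x_1-y)(x_2-y')}{(x_1-y')(x_2-y)}$$
defines a continuous function from $\mathcal P$ into $\mathbb C\setminus\{0\}$. Let $\mathcal R$ be the set where $t_1=0$, $t_k=\ell\epsilon^{4\eta}$ and $\varkappa$ is real and negative. The argument of $\varkappa$ lifts over any $3$-cell having the same boundary as ours. By degree theory applied to $(t_1,t_k,\arg\varkappa)$, every such cell meets $\mathcal R$.

Where $D\neq0$, $\varkappa=1+O(\rho_3/\rho_2)$, so $D$ vanishes over $\mathcal R$. By (4.1), $\sum V(t_j)\leq k\epsilon^{1+15\eta}$ over $\mathcal R$. The gaps exceeding half the mean gap account for half the total length, so that, by (4.4) and the Cauchy–Schwarz inequality,
$$W\geq ck\epsilon^{1+14\eta}/\log(1/\epsilon)$$
over $\mathcal R$. The min-max value over all such cells thus satisfies (5.1) and exceeds the values on their common boundary. By the theorem of Lazer & Solimini [6], it is attained at a critical point of index at most $3$. $\square$

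At every boundary point of $\mathcal P$, there is a direction which strictly improves all saturated inequalities. Indeed, move the heights towards the interior of the convex set over which they range. Move the positions much faster, first dilating each cluster formed by $x_1$, $x_2$, $y$ and $y'$, and then lengthening the ordinary links one after another outwards.

By compactness, the derivatives of the individual terms of $\delta\mathcal B$ at critical points therefore remain bounded as $\delta$ tends to zero. Since the barriers are logarithmic, $\delta\mathcal B$ tends to zero at these points. We now fix a small $\delta$ and a critical point as in Lemma 5.1.2, so that
$$\delta\mathcal B\leq\tfrac12k\epsilon^{1+15\eta},\qquad\tfrac12k\epsilon^{1+15\eta}\leq E-kA(0)\leq2k\epsilon. \tag{5.2}$$

**5.2 - The ordinary links.**

**Lemma 5.2.1**

*Every ordinary link has length greater than $2\rho_1$.*

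**Proof:** In this proof, $Q$ denotes any of the fluxes involved, which are all comparable. A short ordinary link of length $\rho$ and barrier $b$ repels its two necks with force
$$P=\frac{q_mq_n}{2\pi\phi^2\rho}+\delta|b'(\rho)|,$$
directed along the link. By (4.2) and (4.6), the forces of the links at any one neck balance up to $O(Q^2\Lambda)$.

Suppose that some ordinary link has length at most $2\rho_1$. Then $P\geq cQ^2/\rho_1$, which is much greater than $Q^2\Lambda^2$. Follow the chain of necks away from the twins. The next five links exist, since the last neck, having only one link, could not balance such a force. Each of them carries the force $(1+o(1))P$, and so has length at most $C\rho_1$.

Consider variations $\dot x$ of the five interior necks of this chain which preserve the six lengths to first order. They form a space of dimension at least $4$. Let $\Delta_l$ be the relative velocity of the ends of the $l$'th link, in some chart. Then $\ddot\rho_l=|\Delta_l|^2/\rho_l+O(|\dot x|^2)$. Since the ends of the chain are fixed, $\sum|\Delta_l|^2\geq c|\dot x|^2$.

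Along such variations, the mixed derivatives of $F$ in $x$ and $q$ are $O(Q\Lambda)$. The dependence of $q$ on $x$ thus contributes only $O(Q^2\Lambda^2)|\dot x|^2$ to the Hessian. By (4.2) and (4.7),
$$d^2E_\delta(\dot x,\dot x)\leq-cP|\dot x|^2/\rho_1+O(P)|\dot x|^2<0.$$
The index is therefore at least $4$, which is absurd. $\square$

**5.3 - The heights.** By Lemma 5.2.1, the only active barriers which depend on the heights are those of (P1) and (P2). A gap of size $d_{\max}/2$ would make $W$ much greater than $k\epsilon$. Since $\sum V(t_j)\leq k\epsilon$, this contradicts (5.2), so the upper barriers on the gaps are inactive.

By (4.2), (4.5) and (4.6), for variations of the heights,
$$dE=\sum_{j=1}^k\big(e_j-V'(t_j)\big)\,dt_j+\sum_{j=1}^{k-1}Q_j'\,dd_j,$$
where $Q_j'=(1+o(1))Q_j$ and $|e_j|\leq C(Q_{j-1}d_{j-1}+Q_jd_j)$.

For $1\leq j\leq k-1$, define the *tension* $T_j$ to be $Q_j'$ plus $\delta$ times the derivative in $d_j$ of the barriers of (P2). Criticality then reads
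$$T_j-T_{j-1}=e_j-V'(t_j),\qquad1\leq j\leq k, \tag{5.3}$$
where $T_0$ and $T_k$ are non-positive, and vanish unless the corresponding wall is active. Denote $T^*:=\max T_j$.

We say that a gap $i$ *holds* an adjacent gap $j$ whenever the barrier on $d_i/d_j$ is active. In this case, $d_j\leq2d_i/M$, and $Q_j\leq Q_i/20$. If $j$ is not held and $d_j\geq2d_{\min}$, then $T_j\geq Q_j/2$. By (5.2), the largest gap exceeds $\epsilon$, and it is not held. Thus
$$T^*\geq\epsilon^2,\qquad\max d_j\leq CT^*\log(1/\epsilon). \tag{5.4}$$

**Lemma 5.3.1**

*(1) For all $j$, $Q_j\leq\max\big(d_{\min},\,2\max_l20^{-|l-j|}T_l\big)$.*

*(2) If $T_j\geq d_{\min}$ and $|T_l|\leq20^{|l-j|}T_j$ for every gap $l$, then $T_j\asymp Q_j$.*

**Proof:** For (1), pass from $j$ to a gap which holds it, and repeat until reaching a gap which is not held.

For (2), we have $Q_j\leq2T_j$ by (1). Let $I$ consist of $j$ and all gaps reached from $j$ by successive holding, so that $d_l\leq(2/M)^{|l-j|}d_j$ over $I$. No gap of $I$ holds a gap outside $I$. Dilating all the gaps of $I$ by a common factor therefore does not increase the barriers of (P2) to first order. Hence
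$$\tfrac12d_jT_j\leq\sum_Id_lT_l\leq\sum_Id_lQ_l'\leq4d_jQ_j,$$
as desired. $\square$

A *break* is a pair of adjacent indices $(i,i')$ with $T_i\geq d_{\min}$ and $T_{i'}<T_i/10$. We allow $i'$ to equal $0$ or $k$ only when the corresponding wall is active. Its *size* is $T_i$.

**Lemma 5.3.2**

*If there is a break, then some wall is active, and the largest break has size at most $2|V'(t)|$, where $t$ is the height of the sheet at this wall.*

**Proof:** By symmetry, we may suppose that the largest break is $(i,i+1)$. Let $n\leq k$ be maximal such that $T_l<T_i/10$ for $i<l\leq n$. Since there is no larger break, tensions exceed $T_i$ by at most a factor of $10$ per step away from $[i,n]$. By Lemma 5.3.1(1), $Q_l\leq CT_i$ for $i\leq l\leq n+1$.

Over this range, $e_l=o(T_i)$. Furthermore, $V'(t_l)$ varies by at most $Ck\Lambda T_i\sup|V''|$, which is $o(T_i)$ by (4.1). By (5.3) at $l=i+1$, we therefore have $V'(t_l)\geq0.8\,T_i$ throughout. The tension thus decreases by at least $0.7\,T_i$ at each step, so that $n=k$.

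If $i+1<k$, then $T_k<0$, and the wall is active. If $i+1=k$, it is active by definition. In both cases, $V'(t_k)\geq0.8\,T_i$. $\square$

**Lemma 5.3.3**

*We have $W\leq Ck\epsilon^{1+5\eta/2}$. Furthermore, if $V(a_\pm)=\epsilon$, then the wall at $a_\pm$ is inactive.*

**Proof:** By (4.1), $|V'|=o(\epsilon^{2/3})$. By Lemma 5.3.2, there is therefore no break of size $\epsilon^{2/3}$ or more. Suppose that $T_j\geq\epsilon^{2/3}$. Then $T_l\leq10^{|l-j|}T_j$ for all $l$. By Lemma 5.3.1(1) and (5.3), $T_{j\pm1}=(1+o(1))T_j$, and Lemma 5.3.1(2) applies.

Whenever $T_j\geq2\epsilon^{2/3}$, multiplying (5.3) by $T_j+T_{j-1}$ thus yields
$$T_j^2-T_{j-1}^2=-\theta_jV'(t_j)d_j+O(T_j^2d_j),\qquad0<\theta_j\leq C. \tag{5.5}$$
Since $\sum d_j\leq\ell$, Gronwall's inequality and (4.1) give
$$(T^*)^2\leq C(\epsilon^{4/3}+\ell\sup|V'|)\leq C\epsilon^{1-\eta}.$$
Hence $W\leq C\ell T^*\leq Ck\epsilon^{1+5\eta/2}$. By (5.2), $\sum V(t_j)\leq2W$. Since $V\geq\epsilon^{1+2\eta}$ over the rest of $[a_-,a_+]$, at least half of the sheets lie in $[b_-,b_+]$.

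Suppose now that $V(a_+)=\epsilon$ and that this wall is active. Let $j_1$ be the last index with $t_{j_1}\leq b_+$, and let $j_2$ be the last gap with $T_{j_2}>0$. Each gap beyond $j_2$ is held or is smaller than $2d_{\min}$. These gaps therefore have total length $O(\max d_j)$, over which $V$ varies by $o(\epsilon)$. Since $V'\geq0$ over $[b_+,a_+]$, Taylor's theorem, (5.3) and (5.4) yield
$$\frac\epsilon2\leq\sum_{j_1<j\leq j_2}V'(t_j)d_{j-1}\leq\max d_j\,\Big(T_{j_1}-T_{j_2}+\sum|e_j|\Big)\leq C(T^*)^2\log(1/\epsilon).$$
Thus $(T^*)^2\geq c\epsilon/\log(1/\epsilon)$.

Now move from the index at which $T^*$ is attained to any gap $j$ with $t_j\in[b_-,b_+]$. Outside this interval, $V$ is monotone, and the first term on the right of (5.5) only increases the tension along the way. Inside it, the interpolation inequality used in (4.1) gives $|V'|\leq\epsilon_1^{1-\eta}/(b_+-b_-)$, so these terms total at most $C\epsilon_1^{1-\eta}=o((T^*)^2)$. By Gronwall's inequality, $T_j\geq cT^*$.

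At least $k/2-1$ gaps therefore exceed $\epsilon^{1/2+\eta}$. Their total length exceeds $\ell$, which is absurd. The wall at $a_-$ is treated in the same manner. $\square$

**Lemma 5.3.4**

*No barrier of (P1) or (P2) is active, and $Q_{j_0\pm1}\geq0.8\,Q_{j_0}$.*

**Proof:** By Lemma 5.3.3, an active wall lies at a zero of $V'$. The adjacent sheet is within $d_{\min}$ of it, so that $|V'|=o(d_{\min})$ there. By Lemma 5.3.2, there are thus no breaks.

Let $I$ be the maximal interval of gaps, about the one at which $T^*$ is attained, over which $T_j\geq d_{\min}$. For $j\in I$, $T_l\leq10^{|l-j|}T_j$ for all $l$, so that $Q_j$ and $Q_{j\pm1}$ are at most $CT_j$. Denote
$$\kappa:=\big(\Lambda\epsilon^{1-\eta}\big)^{1/2}/\ell,\qquad N_j:=T_j+|V'(t_{j+1})|/\kappa.$$
By (4.1) and (5.3), for consecutive indices of $I$,
$$|N_{j+1}-N_j|\leq C(\kappa+d_j+d_{j+1})N_j.$$
Since $\kappa k\leq2\epsilon^{-15\eta/2}$, it follows by (5.4) that
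$$N_j\geq\epsilon^2\exp(-C\epsilon^{-15\eta/2})$$
over $I$. If $I$ ended before the first or last gap then, there being no breaks, we would have $T_j\leq10d_{\min}$ at this end. By (5.3), we would then have $N_j\leq Cd_{\min}/\kappa$. Since $d_{\min}=\exp(-\epsilon^{-8\eta})$, this is impossible.

All tensions are thus at least $d_{\min}$, and consecutive tensions have ratio at most $10$. An active wall would now produce a break. By Lemma 5.3.1(2), $T_j\asymp Q_j$ for all $j$. Consecutive gaps therefore have ratio bounded independently of $M$, and $d_j\geq c\Lambda_jd_{\min}>2d_{\min}$. For large $M$, no barrier of (P2) is active, and $T_j=Q_j'$.

Finally, suppose that $T_{j_0+1}<0.9\,T_{j_0}$. As in Lemma 5.3.2, the tension then decreases by at least $0.09\,T_{j_0}$ at each of the next twenty steps, and so becomes negative, which is absurd. The same holds for $T_{j_0-1}$. $\square$

**5.4 - The twins.** It remains to study the four necks $x_1$, $x_2$, $y$ and $y'$. Their fluxes are comparable, and we denote any of them by $Q$. By Lemma 5.2.1, all forces on these necks, other than those of the links between them and that of $D$, are $O(Q^2/\rho_1)$.

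**Lemma 5.4.1**

*The twins are at distance greater than $4\rho_3$ from one another, and at distance greater than $2\rho_2$ from $y$ and $y'$.*

**Proof:** Suppose first that the twins are within $4\rho_3$ of one another. Since $\rho_3=o(\rho_2)$, they repel $y$ in almost the same direction, barriers included. The balance of forces at $y$ shows that each of these repulsions is $O(Q^2/\rho_1)$, and the same holds for $y'$.

The twins attract one another with a force of at least $cQ^2/\rho_3$, to which $D$ only adds. This can only be balanced by their own barrier, which is therefore active, so that $D=k\epsilon$. By (5.2) and Lemma 5.3.3, $E_\delta<kA(0)$. This contradicts (5.1).

Suppose now that a twin is within $2\rho_2$ of $y$ or $y'$. There are only four necks. There therefore exist $\rho\in[\rho_2,\rho_1^2]$ and a cluster of them, containing this pair, of diameter $O(\rho)$, such that the others are at distance at least $\rho/\rho_1$ from it.

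Dilate this cluster in a chart. The barriers do not increase, and the forces from outside the cluster contribute $o(Q^2)$. By (4.2), the derivative of $E_\delta$ is at most
$$-\frac1{2\pi\phi^2}\Big(\sum q_mq_n-2\nu q_1q_2\Big)+o(Q^2).$$
Here the sum is over the links of the cluster which contain exactly one twin, $q_1$ and $q_2$ are the fluxes of the twins, and $\nu$ equals $1$ if both twins lie in the cluster and $0$ otherwise.

If $\nu=0$, this derivative is negative. If $\nu=1$, then, by Lemma 5.3.4,
$$\sum q_mq_n\geq0.8\,(q_1+q_2)^2\geq3.2\,q_1q_2,$$
and it is again negative. This contradicts criticality. $\square$

**Proof of Theorem 5.1.1:** By Lemmas 5.2.1, 5.3.4 and 5.4.1, neither $D$ nor any barrier has non-zero derivative at our critical point. It is therefore a critical point of $E$, and $E>kA(0)$ by (5.2). This completes the proof. $\square$

## A - Min-max theory.

**A.1 - Simon–Smith families.** We review here the results used in Chapter 3, following [2]. They hold for any smooth metric over $\mathbb S^3$.

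A *punctate surface* is a closed set of finite area which, outside a finite set of *punctures*, is a smooth, orientable, embedded surface separating $\mathbb S^3$ into two sides. Its *genus* is that of its smooth part.

A *Simon–Smith family* is a family of punctate surfaces, parametrised by a finite complex, with a bounded number of punctures. Its area is required to be continuous, it is upper semicontinuous as a family of sets, and it converges smoothly away from the punctures of the limit. Two surfaces are *close* whenever they are close in the $\mathbf F$-metric, that is, both as varifolds and as mod $2$ cycles.

The *width* of a family is the infimum of its maximal area over all ambient isotopies depending continuously on the parameter. Let $\mathcal W_L$ be the set of varifolds $\sum m_i\Sigma_i$ of mass $L$, where the $\Sigma_i$ are disjoint minimal surfaces and $\sum m_i\operatorname{genus}(\Sigma_i)\leq1$.

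**Theorem A.1.1, Wang & Zhou [18], Chu & Li [2]**

*Let $\Phi$ be a Simon–Smith family of genus at most one and of width $L>0$.*

*(1) $\mathcal W_L$ contains an element all of whose unstable components have multiplicity one.*

*(2) Suppose that $\mathcal W_L$ consists of finitely many connected surfaces of multiplicity one. Then, for all $r>0$, there exist $\vartheta>0$ and a family isotopic to $\Phi$ each of whose members of area at least $L-\vartheta$ is $r$-close to an element of $\mathcal W_L$.*

**A.2 - Topology and local structure.** For any family, $\lambda$ denotes the pull-back of the generator of the first mod $2$ cohomology group of the space of mod $2$ cycles.

**Theorem A.2.1, Chu & Li [2]**

*There exists a Simon–Smith family $\Psi$ of genus at most one, parametrised by an $\mathbb{RP}^5$-bundle $Y$ over $\mathbb{RP}^2\times\mathbb{RP}^2$, and containing the space of Clifford tori, such that*

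*(1) $\lambda^5\alpha^2\beta^2\neq0$ for some $\alpha,\beta\in H^1(Y;\mathbb Z_2)$; and*

*(2) every loop of members of genus one deforms, through such loops, to a loop of Clifford tori.*

*Furthermore,*

*(3) $\lambda^5=0$ for every Simon–Smith family of genus zero.*

**Theorem A.2.2, Chu & Li [2], Chu, Li & Wang [3]**

*For every smooth sphere $\Sigma$ and all $r_1>0$, there exists $r>0$ with the following property. Every punctate surface of genus at most one which is $r$-close to $\Sigma$, or has area less than $r$, has genus zero outside some ball of radius $r_1$.*

**Theorem A.2.3, White, Marques & Neves [10]**

*Let $\Sigma$ be a non-degenerate minimal surface of index $n\geq1$. There exists a smooth family $(F_v)$ of diffeomorphisms, parametrised by the closed unit ball of $\mathbb R^n$, with $F_0=\operatorname{Id}$, such that $v\mapsto|F_v\Sigma|$ has negative-definite Hessian, and such that $\max_v|F_vS|\geq|\Sigma|$ for every mod $2$ cycle $S$ sufficiently close to $\Sigma$.*

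## B - Bibliography.

[1] Brendle S., Embedded minimal tori in $S^3$ and the Lawson conjecture, *Acta Math.*, **211**, (2013), 177–190

[2] Chu A. C.-P., Li Y., Existence of 5 minimal tori in 3-spheres of positive Ricci curvature, arXiv:2409.09315

[3] Chu A. C.-P., Li Y., Wang Z., Min-max theory and minimal surfaces with prescribed genus, arXiv:2507.23239

[4] Chu A. C.-P., Stern D., Minimal surface doublings and electrostatics for Schrödinger operators, preprint, (2025)

[5] Kapouleas N., McGrath P., Generalizing the linearized doubling approach, I, *Camb. J. Math.*, **11**, (2023)

[6] Lazer A. C., Solimini S., Nontrivial solutions of operator equations and Morse indices of critical points of min-max type, *Nonlinear Anal.*, **12**, (1988), 761–775

[7] Li X., Wang Z., Existence of embedded minimal tori in three-spheres with positive Ricci curvature, arXiv:2409.10391

[8] Magaño C. V. S., Smith G., On eternal mean curvature flows of tori in perturbations of the unit sphere, arXiv preprint, (2020)

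[9] Marques F. C., Neves A., Morse index and multiplicity of min-max minimal hypersurfaces, *Camb. J. Math.*, **4**, (2016), 463–511

[10] Marques F. C., Neves A., Morse index of multiplicity one min-max minimal hypersurfaces and topology, *Adv. Math.*, **378**, (2021)

[11] Meeks W., Simon L., Yau S.-T., Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature, *Ann. of Math.*, **116**, (1982), 621–659

[12] Schoen R., Estimates for stable minimal surfaces in three dimensional manifolds, *Ann. of Math. Stud.*, **103**, (1983), 111–126

[13] Schoen R., Yau S.-T., The existence of a black hole due to condensation of matter, *Comm. Math. Phys.*, **90**, (1983), 575–579

[14] Sharp B., Compactness of minimal hypersurfaces with bounded index, *J. Diff. Geom.*, **106**, (2017), 317–339

[15] Song A., Existence of infinitely many minimal hypersurfaces in closed manifolds, *Ann. of Math.*, **197**, (2023), 859–895

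[16] Traizet M., Adding handles to Riemann's minimal surfaces, *J. Inst. Math. Jussieu*, **1**, (2002), 145–174

[17] Wang Z., Zhou X., Min-max minimal hypersurfaces with higher multiplicity, arXiv preprint, (2022)

[18] Wang Z., Zhou X., Existence of four minimal spheres in $S^3$ with a bumpy metric, arXiv:2305.08755

[19] Wang Z., Zhou X., Existence of two embedded minimal spheres in $S^3$ with an arbitrary metric, arXiv:2607.08631

[20] White B., Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals, *Invent. Math.*, **88**, (1987), 243–256

[21] White B., Every three-sphere of positive Ricci curvature contains a minimal embedded torus, *Bull. Amer. Math. Soc.*, **21**, (1989), 71–75

[22] White B., The space of minimal submanifolds for varying riemannian metrics, *Indiana Univ. Math. J.*, **40**, (1991), 161–200

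[23] White B., The maximum principle for minimal varieties of arbitrary codimension, *Comm. Anal. Geom.*, **18**, (2010), 421–432

[24] Wiygul D., Minimal surfaces in the 3-sphere by stacking Clifford tori, *J. Diff. Geom.*, **114**, (2020), 467–549
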